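# The conjugacy problem in the plane Cremona group

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We give an algorithm which decides whether two finite sequences of birational transformations of the plane with algebraic coefficients are simultaneously conjugate. In particular, conjugacy is decidable both for elements and for finite subgroups of the plane Cremona group. This holds although the degree of a conjugating map cannot be bounded in terms of the degrees of the given maps.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Conjugacy of group actions on the plane. 4. Remarks on other ground fields.

## 1. Introduction

Our ground field is $\mathbb K=\overline{\mathbb Q}$, and $\mathrm{Cr}$ denotes the group of birational transformations of $\mathbb P^2_{\mathbb K}$. By the Nullstellensatz, sequences in $\mathrm{Cr}$ which are conjugate over $\mathbb C$ are conjugate over $\mathbb K$.

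An element $f\in\mathrm{Cr}$ is called *elliptic*, a *Jonquières twist*, a *Halphen twist* or *loxodromic* according as $\deg f^n$ is bounded or grows linearly, quadratically or exponentially. The *Jonquières group* $J$ consists of the maps
$$(x,y)\mapsto(\gamma x,\,A(x)\cdot y),\qquad \gamma\in \mathrm{PGL}_2(\mathbb K),\ A\in\mathrm{PGL}_2(\mathbb K(x)).$$
A *Halphen surface* is a rational surface with a relatively minimal genus one fibration. The following description combines work of Gizatullin, Diller and Favre, Cantat, and Lonjou, Przytycki and Urech.

**Proposition 1.1** ([Gi], [DF], [Ca], [LPU]). *A finitely generated subgroup $\Gamma\subseteq\mathrm{Cr}$ has exactly one of the following types.*

- (B) *$\Gamma$ is conjugate to a group of projective automorphisms of a smooth surface $S\subseteq\mathbb P^N$.*
- (J) *$\Gamma$ is conjugate into $J$ and contains a Jonquières twist.*
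- (H) *$\Gamma$ is conjugate into the automorphism group of a Halphen surface and contains a Halphen twist.*
- (L) *$\Gamma$ contains a loxodromic element.*

*A twist of either kind preserves only one fibration.*

Cornulier [Co] showed that finitely generated subgroups of Cremona groups have solvable word problem. We consider Dehn's second problem for $\mathrm{Cr}$, in its simultaneous form.

**Problem.** Given $f_1,\dots,f_r,g_1,\dots,g_r\in\mathrm{Cr}$, decide whether some $h\in\mathrm{Cr}$ satisfies $hf_ih^{-1}=g_i$ for all $i$.

We call such an $h$ a *conjugator*. The closest earlier result is due to Blanc and Cantat [BC]: two conjugate loxodromic elements of degree at most $d$ have a conjugator of degree at most $(2d)^{57}$. Elliptic elements are classified in [Bl1], [Bl2] and [BDe]. Finite subgroups are listed in [DI], where the description of their conjugacy classes is left incomplete; linear actions are treated in [CTZ]. To our knowledge the Problem was open even for $r=1$. For Jonquières twists no bound like that of [BC] exists (Example 3.10).

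We solve the Problem for all $r$; see Theorem 3.5. Most of the work concerns groups which preserve a pencil of rational curves. For these we reduce the possible actions of a conjugator on the base to finitely many, or to finitely many cosets of a cyclic group. What remains is a system of difference equations or a torsor over a function field. A finite group may preserve many pencils. We show that the links between its Mori fibre spaces preserve a configuration of points on $\mathbb P^1$, and deduce that the classes of these spaces form a finite computable graph.

Section 2 collects the algorithms we use and develops the tools for $J$. Section 3 treats finite groups and then proves the main theorem. Section 4 comments on the ground field.

## 2. Preliminaries

### 2.1. Effective tools

We use the following algorithms.

- (E1) Quantifier elimination over $\mathbb K$, and decomposition of varieties over $\mathbb K$ or $\mathbb K(t)$ into irreducible and geometrically irreducible components.
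- (E2) Computation of the lattice of multiplicative relations among finitely many elements of $\mathbb K^*$ [Ma]. In particular, one can solve $q^n=c$ for $n\in\mathbb Z$.
- (E3) Computation of the Zariski closure of a finitely generated matrix group [DJK].
- (E4) Computation of a $\mathbb K$-basis of the finite-dimensional space of rational solutions of $Y(\gamma x)=M(x)Y(x)$. Here $M\in\mathrm{GL}_n(\mathbb K(x))$, and $\gamma x=x+1$ or $\gamma x=qx$ with $q$ not a root of unity.

For (E4), each entry of $Y$ satisfies a computable scalar equation, to which Abramov's algorithms [Ab] apply. The equations $q^n=c$ occurring in them are solved by (E2).

By (E1), the conjugators of degree at most $N$ form a computable constructible family. So it suffices to bound their degree effectively.

We often *search*: if a finite object with a verifiable property is known to exist, enumeration finds it. Finitely many searches can run in parallel. Results quoted over $\mathbb C$ provide such objects over $\mathbb K$, because the existence of an object of given degree is a first-order statement.

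The group $\mathrm{Cr}$ acts by isometries on an infinite-dimensional real hyperbolic space with a base point $o$, and $\cosh d(o,ho)=\deg h$ [Ca]. A loxodromic element $f$ has an axis, and its translation length is at least the logarithm of Lehmer's number [BC]. Moreover, $\langle f\rangle$ has finite index in the centralizer of $f$ ([Ca], [BC]). Finally, $\deg u^2\ge 3^{19}\deg u$ implies that $u$ is loxodromic [Xi].

### 2.2. The Jonquières group and associated trees

Put $L=\mathbb K(x)$. We write $\bar j\in\mathrm{PGL}_2(\mathbb K)$ for the action of $j\in J$ on the base, and call $j$ *vertical* if $\bar j=1$. A vertical $j$ with matrix $A$ has the invariant $I(j)=(\operatorname{tr}A)^2/\det A\in L$.

As in [LPU], we use the Bruhat–Tits trees $T_p$ of $\mathrm{PGL}_2(L)$ at the points $p\in\mathbb P^1$. The vertices of $T_p$ are the smooth models of $\mathbb P^1_L$ over $\mathcal O_p$. Let $o_p$ be the product model. An element $j$ gives isometries $T_p\to T_{\bar jp}$, and we set
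$$\|j\|=\sum_p d(jo_p,o_{\bar jp}).$$
If the matrix of $j$ has coprime polynomial entries of maximal degree $e$, then $\|j\|=2e$ and $e\le\deg j\le e+2$. Hence $j$ is a twist if and only if $\|j^n\|$ is unbounded.

Suppose that $\gamma=\bar j$ has infinite order and $\gamma p\neq p$. The vertices
$$u_p=j^n o_{\gamma^{-n}p},\qquad w_p=j^{-n}o_{\gamma^np}$$
are independent of $n\gg0$. Let $\Sigma(j)$ be the set of such $p$ with $u_p\ne w_p$. This is a version of the persistent base points of [BDe].

The set $\Sigma(j)$ is a union of $\gamma$-orbits, each of which meets the finite set $\{p: jo_p\neq o_{\gamma p}\}$. It is therefore computable, using (E2). Also $\Sigma(hjh^{-1})=\bar h\Sigma(j)$ for $h\in J$.

**Lemma 2.1.**

1. *A vertical $j$ is a twist if and only if $I(j)$ is non-constant.*
2. *If $\bar j$ has infinite order, then $j$ is a twist if and only if $\Sigma(j)\ne\emptyset$ or $j$ acts hyperbolically on $T_p$ for a fixed point $p$ of $\bar j$.*

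*In particular, one can decide whether $j\in J$ is a twist.*

*Proof.* (1) At a pole of $I(j)$, the element $j$ acts hyperbolically. If $I(j)$ is constant, then either $j^2=1$ or all powers of $j$ are represented in the $\mathbb K$-span of $1$ and $A/\operatorname{tr}A$.

(2) If $p\in\Sigma(j)$, then $j^{a+b}o_{\gamma^{-a}p}\ne o_{\gamma^bp}$ for all large $a,b$. So $\|j^n\|$ is unbounded. The same is clear in the hyperbolic case.

If $\Sigma(j)=\emptyset$, the family $(u_p)$ is $j$-invariant and agrees with $(o_p)$ almost everywhere. The non-fixed points then contribute a bounded amount to $\|j^n\|$. So does a fixed point at which $j$ is not hyperbolic.

Finally, $j$ is hyperbolic on $T_p$ exactly when $d(o_p,j^2o_p)>d(o_p,jo_p)$. If $\bar j$ has finite order, we apply (1) to a power of $j$. ∎

The next lemma is an effective counterpart of finiteness results for centralizers in [Zh]. Its second case uses the usual formal invariants of difference equations [PS].

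**Lemma 2.2.** *Let $f,g\in J$ be twists with $\bar f$ of infinite order. One can compute a finite set $F\subseteq\mathrm{PGL}_2(\mathbb K)$ such that every $h$ with $hfh^{-1}=g$ has the form $h_0f^n$, with $h_0\in J$ and $\bar h_0\in F$.*

*Proof.* By uniqueness of the invariant fibration, $h\in J$. We may assume that $\bar f=\bar g=\gamma$ is $x+1$ or $qx$. Then $\bar h$ lies in the centralizer $C$ of $\gamma$. This group is $\mathbb G_a$ or $\mathbb G_m$, and it acts simply transitively on the non-fixed points. If $\Sigma(f)\neq\emptyset$, the equality $\bar h\Sigma(f)=\Sigma(g)$ leaves finitely many classes in $C/\langle\gamma\rangle$.

Otherwise $f$ is hyperbolic at a fixed point $p$, and we may assume that $g$ is too. Choose $t=x$ or $t=1/x$ as a parameter at $p$. After possibly inverting $q$, we have $\gamma t=qt$ or $\gamma t=t/(1+t)$. The two fixed ends of $f$ give a fibre coordinate $z$ over $\mathbb K((t))$ in which
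$$f(t,z)=(\gamma t,\lambda(t)z),\qquad \lambda=c\,t^k(1+\varepsilon t+\cdots),\quad k>0.$$
The coordinate $z$ is unique up to a factor $e(t)$, which multiplies $\lambda$ by $e(\gamma t)/e(t)$. If $e$ has order $\nu$, this quotient is $q^\nu+O(t)$ in the first case and $1-\nu t+O(t^2)$ in the second.

Thus $f$ and $g$ must have the same $k$. Writing $\bar ht=st$, respectively $\bar ht=t/(1+st)$, we obtain
$$s^kc_g\in c_f\,q^{\mathbb Z},\qquad\text{respectively}\qquad ks\in\varepsilon_g-\varepsilon_f+\mathbb Z.$$
Again only finitely many classes modulo $\langle\gamma\rangle$ remain.

It remains to compute $k,c,\varepsilon$. We search for a fibre coordinate $y$ over $L$ in which $f$ acts by
$$y\mapsto\frac{ay+b}{b'y+1},\qquad \operatorname{ord}a>0,\quad \operatorname{ord}b,\ \operatorname{ord}b'\ge \operatorname{ord}a+2.$$
Any sufficiently good approximation of $z$ will do. In any such coordinate, the contraction principle gives fixed ends $y=y_0$ and $1/y=w_0$, where $y_0$ and $w_0$ have order at least $\operatorname{ord}a+2$. Taking $z=(y-y_0)/(1-w_0y)$ gives $\lambda=a(1+O(t^2))$. ∎

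**Lemma 2.3.** *Given two sequences in $J$ and $m\in\mathrm{PGL}_2(\mathbb K)$, one can decide whether there is a conjugator $h\in J$ with $\bar h=m$. If the group $\bar\Gamma=\langle\bar f_1,\dots,\bar f_r\rangle$ is infinite, these conjugators form a computable constructible family.*

*Proof.* After conjugating by $(mx,y)$ we may assume $m=1$ and $\bar f_i=\bar g_i=\gamma_i$. Let $A_i,B_i$ be the matrices of $f_i,g_i$. We have to solve
$$P(\gamma_ix)A_i(x)=B_i(x)P(x),\qquad P\in\mathrm{PGL}_2(L).\tag{2.1}$$
By Schur's theorem, a search either lists all of $\bar\Gamma$ or finds an element of infinite order in it.

In the second case, identify $\mathrm{PGL}_2$ with $\mathrm{SO}_3$ by the adjoint representation. The equation (2.1) for that element becomes a linear system for a $3\times3$ matrix, which (E4) solves. Membership in $\mathrm{SO}_3$ and the remaining equations are polynomial conditions on the finite-dimensional solution space.

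In the first case put $k_0=L^{\bar\Gamma}\cong\mathbb K(t)$. Then (2.1) defines a closed $k_0$-subvariety $Y$ of the Weil restriction $R_{L/k_0}\mathrm{PGL}_2$. If non-empty, $Y$ is a torsor under the linear group $Z$ obtained by taking $B_i=A_i$. Torsors under connected linear groups over $k_0$ are trivial ([Se], III.2.3). Hence $Y(k_0)\ne\emptyset$ if and only if some geometric component of $Y$ is defined over $k_0$. This is decidable by (E1). ∎

**Corollary 2.4.** *From generators of $\Gamma$ one can compute its type, together with a model and an element as in Proposition 1.1.*

*Proof.* We run four searches. Type (B) is verified directly, and type (J) by Lemma 2.1. For (H) we look for a Halphen model and a word which acts with infinite order on its Picard group. For (L) we look for a word $u$ with $\deg u^2\ge3^{19}\deg u$; every high power of a loxodromic element qualifies. ∎

### 2.3. Sarkisov links and the associated graph

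Let $G$ be a finite group. A *$G$-Mori fibre space* is a smooth projective rational surface $S$ with a faithful $G$-action, of one of two kinds:

- a del Pezzo surface with $\operatorname{rk}\operatorname{Pic}(S)^G=1$;
- an equivariant conic bundle over $\mathbb P^1$ with $\operatorname{rk}\operatorname{Pic}(S)^G=2$.

Every embedding $G\to\mathrm{Cr}$ has such a model. Two models of the first kind are *equivalent* if they are equivariantly isomorphic. Two conic bundles are *equivalent* if an equivariant birational map respects the fibrations, that is, if the embeddings $G\to J$ are conjugate in $J$.

A *link* is a del Pezzo $G$-surface $X$ with $\operatorname{rk}\operatorname{Pic}(X)^G=2$. Its two extremal contractions give two Mori fibre spaces, called its *ends*.

In analogy with the graphs of affine rulings in [BDu], let $\mathcal F_G$ be the graph whose vertices are the equivalence classes of $G$-Mori fibre spaces. Two vertices are joined if they are represented by the ends of a link. The equivariant Sarkisov program then takes the following form.

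**Theorem 2.5** ([Is]; [DI], §7). *Two $G$-Mori fibre spaces are equivariantly birational if and only if their classes lie in the same component of $\mathcal F_G$.*

## 3. Conjugacy of group actions on the plane

### 3.1. Finite groups and their configurations

In this subsection $G$ is finite. Recall that in characteristic zero $G$ has only finitely many conjugacy classes of homomorphisms to a given linear algebraic group.

For an embedding $\rho:G\to J$, let $\Delta(\rho)$ be the set of $p\in\mathbb P^1$ whose stabilizer $G_p$ fixes no vertex of $T_p$. Equivalently, some element of $G_p$ moves $o_p$ by an odd distance. This set is finite and computable. For a Mori conic bundle it is the set of points under the singular fibres, because the two components of such a fibre are interchanged by $G_p$.

**Lemma 3.1.** *Over any algebraically closed field of characteristic zero, there are only finitely many embeddings $\rho:G\to J$ with prescribed $\bar\rho$ and $\Delta(\rho)$, up to vertical conjugation.*

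*Proof.* We keep the notation $\mathbb K$ for the field. Let $G_0=\ker\bar\rho$, and let $Y(\rho,\rho')$ be the $k_0$-variety defined by (2.1). Over $\bar k_0$, the generic fibre $\mathbb P^1_L$ splits into lines permuted simply transitively by $G/G_0$. So $Y(\rho,\rho')$ becomes the variety of elements of $\mathrm{PGL}_2$ conjugating $\rho|_{G_0}$ to $\rho'|_{G_0}$.

There are finitely many geometric conjugacy classes of these restrictions. We may therefore fix $\rho_0$ and consider only those $\rho$ with $Y(\rho_0,\rho)\ne\emptyset$.

The scheme of components $\pi_0Y(\rho_0,\rho)$ is a torsor under the finite étale group $\pi_0Y(\rho_0,\rho_0)$. Let $p\notin\Delta(\rho)$ satisfy $G_p=G_0$. The completions of $L$ and $k_0$ at $p$ are the same field $\mathbb K((t))$. Over it, both actions of $G_0$ are conjugate into $\mathrm{PGL}_2(\mathbb K[[t]])$, and hence into $\mathrm{PGL}_2(\mathbb K)$. So $Y(\rho_0,\rho)$ becomes constant, and the torsor is unramified at the image of $p$.

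The line has finitely many covers of given degree with branch locus in a given finite set. Thus only finitely many torsors occur. If $\rho$ and $\rho'$ give isomorphic torsors, then $\pi_0Y(\rho,\rho')$ has a $k_0$-point. As in Lemma 2.3, so does $Y(\rho,\rho')$. ∎

**Corollary 3.2.** *Conjugacy in $J$ of two embeddings $G\to J$ is decidable. So is equivalence of $G$-Mori fibre spaces.*

*Proof.* The set of $m\in\mathrm{PGL}_2(\mathbb K)$ carrying $(\bar\rho,\Delta(\rho))$ to $(\bar\rho',\Delta(\rho'))$ is empty or a coset of an algebraic group $M_0$. Conjugation by $(mx,y)$ makes $M_0$ act on the finite set of Lemma 3.1. The identity component of $M_0$ is generated by divisible groups, so it acts trivially. It therefore suffices to apply Lemma 2.3 to one $m$ in each component of the coset.

Equivariant isomorphism of del Pezzo surfaces is decided by (E1), using the embeddings by $|-3K|$. ∎

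We attach a *configuration* to each Mori fibre space other than a del Pezzo surface of degree at most $3$:

- If $K_S^2\ge5$, the configuration is declared trivial.
- For a conic bundle with $K_S^2=8-|\Delta|\le4$, it is $\Delta$ modulo $\mathrm{PGL}_2$.
- For a quartic del Pezzo surface, it is the set of five singular quadrics in the defining pencil, modulo $\mathrm{PGL}_2$.

In the last case the configuration determines the surface, by simultaneous diagonalization.

**Lemma 3.3.** *Over any algebraically closed field of characteristic zero, the following hold.*

1. *The ends of a link $X$ with $K_X^2\le2$ are equivalent.*
2. *The ends of a link with $K_X^2\ge3$ have the same configuration.*
3. *Only finitely many vertices of $\mathcal F_G$ have a given configuration.*

*Proof.* (1) The Geiser or Bertini involution commutes with $G$ and acts by $-1$ on $K_X^\perp$. Hence it interchanges the two extremal rays.

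(2) We may assume that one end has degree at most $4$. Then either $X$ is a conic bundle of degree $3$ or $4$, or $X$ is the blowup of a quartic del Pezzo surface at one point.

Suppose $K_X^2=4$, with fibre class $F$. Then $-K_X-F$ defines the other conic bundle. Together the two fibrations make $X$ a double cover of $\mathbb P^1\times\mathbb P^1$, branched along a smooth curve $B$ of bidegree $(2,2)$. The two configurations are the branch sets of the two projections of $B$. Since $B$ has genus one, they are projectively equivalent.

Suppose $K_X^2=3$. Then $-K_X=F+E$ with $F$ a conic class and $E$ a line. The ends are the conic bundle $|F|$ and the quartic surface $S$ obtained by contracting $E$ to a point $s$. The fibres of $|F|$ come from the sections $S\cap T_sQ$, where $Q$ runs through the pencil of quadrics containing $S$. If $Q$ is singular, then $Q\cap T_sQ$ is a pair of planes, and the fibre is reducible. This accounts for all five singular fibres.

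(3) For conic bundles there are finitely many choices of $\Delta$ modulo $\mathrm{PGL}_2$. For each, there are finitely many classes of homomorphisms from $G$ to the stabilizer of $\Delta$, and Lemma 3.1 applies. For del Pezzo surfaces there are finitely many underlying surfaces, each with a linear algebraic automorphism group. ∎

**Proposition 3.4.** *Conjugacy of two embeddings of a finite group in $\mathrm{Cr}$ is decidable.*

*Proof.* Search for Mori fibre spaces $S,S'$ representing the embeddings. A del Pezzo surface of degree at most $3$ is the only vertex of its component, by Lemma 3.3(1). In that case Corollary 3.2 suffices. Otherwise we may assume that $S$ and $S'$ have the same configuration $c$.

Let $\mathcal R$ be the family of anticanonically embedded links of degree at least $3$ with configuration $c$. These surfaces, their lines and conics, and their extremal contractions are given by equations of bounded degree, and $G$ acts linearly. So $\mathcal R$ and the ends of its members form computable constructible families.

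Call two embedded Mori fibre spaces *$N$-equivalent* if an equivalence and its inverse are given by forms of degree at most $N$. This is a first-order condition. We search for $N$ and a list $S_1,\dots,S_l$, containing $S$ and $S'$, such that

$(*)$ each end of each member of $\mathcal R$ is $N$-equivalent to some $S_i$.

Condition $(*)$ is verifiable by (E1). To see that the search terminates, work first over $\mathbb C$ and list all vertices with configuration $c$, using Lemma 3.3(3). The members of $\mathcal R(\mathbb C)$ satisfying $(*)$ for $N=1,2,\dots$ form an increasing sequence of constructible sets covering $\mathcal R(\mathbb C)$. As $\mathbb C$ is uncountable, one of them is everything. The existence of such a list, of given length and degrees, is a first-order statement. So it holds over $\mathbb K$.

Now join $S_i$ and $S_j$ if they are equivalent, or if they are $N$-equivalent to the two ends of a member of $\mathcal R$. Both conditions are decidable, by Corollary 3.2 and (E1). By $(*)$, Lemma 3.3 and Theorem 2.5, the embeddings are conjugate if and only if $S$ and $S'$ are connected in this finite graph. ∎

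### 3.2. Finitely generated groups

We can now state the main result.

**Theorem 3.5.** *There is an algorithm which, given $f_1,\dots,f_r,g_1,\dots,g_r\in\mathrm{Cr}$, decides whether there exists $h\in\mathrm{Cr}$ with $hf_ih^{-1}=g_i$ for all $i$, and produces such an $h$ if there is one.*

Let $\Gamma=\langle f_1,\dots,f_r\rangle$. In each of the next four lemmas both sequences are assumed to have the indicated type. Elements of $\Gamma$ are always given as words in the $f_i$. The *counterpart* of such an element is the same word in the $g_i$. Whenever a computed invariant differs for the two sequences, the algorithm stops with a negative answer.

**Lemma 3.6.** *Conjugacy is decidable for sequences of type* (B).

*Proof.* Let $S,S'$ be the two projective models. By (E3), compute the Zariski closure $G$ of the group generated by the pairs $(f_i,g_i)$. The stabilizer of the graph of a birational map is closed, so the conjugators are exactly the $G$-equivariant birational maps $S\dashrightarrow S'$. We may assume that $G$ acts faithfully on both surfaces. By Proposition 3.4, we may also assume that $G$ is infinite.

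If there are open orbits, the question is whether their stabilizers are conjugate in $G$. This is decided by (E1).

Otherwise the $G^\circ$-orbits form a pencil of rational curves on each surface. We conjugate both actions into $J$, with $G^\circ$ vertical. Then all conjugators lie in $J$.

Two commuting, linearly independent elements of $\operatorname{Lie}G$ give proportional elements of $\mathfrak{sl}_2(L)$. Their ratios for the two actions are non-constant functions $\varphi,\varphi'\in L$, and a conjugator satisfies $\varphi'\circ\bar h=\varphi$. This leaves finitely many $\bar h$, and Lemma 2.3 applies.

If there is no such pair, then $G^\circ$ is $\mathbb G_m$, $\mathbb G_a$, $\mathbb G_a\rtimes\mathbb G_m$ or $\mathrm{PGL}_2$. In a suitable fibre coordinate it acts in the standard way.

For $G^\circ=\mathbb G_m$, search for a finite subgroup $G_1$ which meets every component of $G$ and contains $\mu_3\subseteq G^\circ$. Such a subgroup exists by the Borel–Serre lemma. A faithful vertical $\mathbb G_m$-action is determined by its restriction to $\mu_3$. Hence an element of $J$ is $G$-equivariant if and only if it is $G_1$-equivariant, and Corollary 3.2 applies.

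In the other three cases, the vertical subgroup of $G$ normalizes $G^\circ$. So it is conjugate over $L$ to one of the constant subgroups $\mathbb G_a\rtimes\mu_n$, $\mathbb G_a\rtimes\mathbb G_m$ or $\mathrm{PGL}_2$. These have connected centralizers. Let $m$ intertwine the two finite base actions. As in Lemmas 2.3 and 3.1, a conjugator over $m$ exists if and only if the two constant embeddings of the vertical subgroup are conjugate. This condition is independent of $m$, so it suffices to test one $m$. ∎

**Lemma 3.7.** *Conjugacy is decidable for sequences of type* (J).

*Proof.* Put both sequences in $J$. All conjugators lie in $J$, since they conjugate a twist to a twist. If only finitely many $m$ intertwine the base actions, Lemma 2.3 applies. Assume that there are infinitely many.

We attach two kinds of functions $\varphi\in L$ to $\Gamma$:

- the invariant $I(u)$ of a vertical $u\in\Gamma$;
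- the ratio $a_1/a_2$ for two non-trivial elements which, in some common fibre coordinate, are $(x,y+a_1(x))$ and $(x,y+a_2(x))$.

A conjugator satisfies $\varphi'\circ\bar h=\varphi$, where $\varphi'$ is defined by the counterparts. So a non-constant $\varphi$ leaves finitely many $\bar h$, and Lemma 2.3 applies again.

**Claim.** *Suppose that all these functions are constant. Then there are a twist $f\in\Gamma$, with $\gamma=\bar f$ of infinite order, and a fibre coordinate such that the commutators $c_i=ff_if^{-1}f_i^{-1}$ satisfy one of the following, with constants $\alpha,\beta_i,\lambda$.*

- (a) *All $c_i$ are trivial.*
- (b) *$f=(\gamma x,\alpha y+b(x))$ and $c_i=(x,y+\beta_i)$.*
- (c) *$f=(\gamma x,b(x)y)$, $f_i=(\gamma_ix,b_i(x)y^{\epsilon_i})$ with $\epsilon_i=\pm1$, and $c_i=(x,\beta_iy)$. Moreover, $\Gamma$ contains an element $u=(x,\lambda y)$ with $\lambda\ne\pm1$.*

*Proof of the Claim.* Let $f\in\Gamma$ be a twist. By Lemma 2.1(1), $\gamma$ has infinite order. The centralizer of $\bar\Gamma$ is infinite, so it equals the centralizer $C$ of $\gamma$. Hence $\bar\Gamma\subseteq C$, and the commutator subgroup $\Gamma'$ is vertical. Let $H$ be the identity component of the Zariski closure of $\Gamma'$ in $\mathrm{PGL}_2$ over $L$.

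If $H=1$, then $\Gamma'$ is finite. A power of $f$ is then central, which gives (a).

Suppose $H=\mathrm{PGL}_2$. The lifts of $[\Gamma',\Gamma']$ to $\mathrm{SL}_2(L)$ have constant traces and span $M_2(L)$. The trace form shows that their $\mathbb K$-span is a four-dimensional algebra. By the Skolem–Noether theorem we may take this algebra to be $M_2(\mathbb K)$. Since $f$ normalizes it, $f$ has a constant matrix. This is impossible for a twist.

Suppose that $H$ is unipotent or a Borel subgroup. We may assume that $\Gamma$ preserves $y=\infty$ and contains $(x,y+1)$. By hypothesis, all vertical translations in $\Gamma$ are constant. Conjugating $(x,y+1)$ shows that every element of $\Gamma$ has a constant coefficient of $y$. Thus commutators are translations, and (b) holds.

Suppose that $H$ is a torus. It contains an element $u\in\Gamma'$ of order greater than $2$. The two fixed points of $u$ have distinct constant multipliers, so both are defined over $L$. Place them at $y=0,\infty$. The group $\Gamma$ preserves this pair, and commutators fix both points and have constant multipliers. Replacing $f$ by $f^2$ gives (c). This proves the Claim.

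We search in parallel for a non-constant $\varphi$ and for data as in the Claim. Suppose that the second search succeeds. By Lemma 2.2, every conjugator is $h_0f^n$, where $\bar h_0\in F$ and $h_0$ conjugates $f$ to its counterpart. By Lemma 2.3, these $h_0$ form a computable constructible family $\mathcal Y$.

In case (a) the exponent $n$ is irrelevant, and (E1) decides the question.

In case (b) we have
$$f^nf_if^{-n}=(x,y+s_n\beta_i)\circ f_i,$$
where $s_n=n$ if $\alpha=1$, and $s_n=(\alpha^n-1)/(\alpha-1)$ otherwise. Consider the set of $s\in\mathbb K$ for which some $h_0\in\mathcal Y$ conjugates every $(x,y+s\beta_i)\circ f_i$ to $g_i$. It is computable and is finite or cofinite. By (E2) we can decide whether it contains some $s_n$.

In case (c), $f$ commutes with $u$, so $h_0$ must also conjugate $u$ to its counterpart. A vertical map commuting with $u$ and $f$ is $(x,ay)$ with $a\in\mathbb K^*$. Thus $h_0=h_1\circ(x,ay)$, where $h_1$ lies in a computable finite list. For each $h_1$ the remaining conditions are
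$$h_1^{-1}g_ih_1f_i^{-1}=(x,\beta_i^n\,a^{1-\epsilon_i}\,y),\qquad i=1,\dots,r.$$
Eliminating $a^2$ leaves a system of equations $q_j^n=d_j$, which (E2) solves. ∎

**Lemma 3.8.** *Conjugacy is decidable for sequences of type* (H).

*Proof.* Let $X,X'$ be the Halphen models. They are blowups of $\mathbb P^2$ at nine points; let $\ell,\ell'$ be the classes of a line. We compute degrees in these plane models. A conjugator $h$ respects the fibrations, so it is an isomorphism $X\to X'$ by relative minimality.

The negative of the intersection form makes $E=(K_X^\perp/\mathbb ZK_X)\otimes\mathbb R$ a Euclidean space. Let $R\subseteq E$ be spanned by the components of the reducible fibres. An automorphism $\tau$ acting trivially on $E$ has a vector $a(\tau)\in E$ such that
$$\tau^*D-D\equiv(-K_X\cdot D)\,a(\tau)\pmod{K_X}.$$
By [Gi] (see also [CD], §2), $\operatorname{Aut}(X)$ has a normal subgroup $\Lambda$ of such automorphisms which $a$ maps isomorphically onto a lattice in $R^\perp$. This isomorphism is compatible with conjugation. Hence the elements of $\Lambda$ commuting with $\Gamma$ span
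$$W=\{v\in R^\perp: f_i^*v=v\text{ for all }i\}.$$
By a search we find automorphisms $\tau_1,\dots,\tau_s$ commuting with $\Gamma$, whose vectors $a(\tau_j)$ form a basis of $W$.

For a conjugator $h$, put $D=h^*\ell'$ and let $v\in E$ be the class of $D-\ell$. Then $|v|^2=2\deg h-2$.

Let $-\mu K_X$ be the fibre class. Since $D$ and $\ell$ are nef, $|v\cdot C|\le3\mu$ for every fibre component $C$. Moreover, $f_i^*D=h^*g_i^*\ell'$, and so
$$|v-f_i^*v|\le\sqrt{2\deg g_i-2}+\sqrt{2\deg f_i-2}.$$
These inequalities bound the distance from $v$ to $W$ effectively.

Replacing $h$ by the conjugator $h\tau_j^{\pm1}$ changes $v$ by $\pm3a(\tau_j)$. So if a conjugator exists, there is one for which $|v|$, and hence $\deg h$, is below a computable bound. ∎

**Lemma 3.9.** *Conjugacy is decidable for sequences of type* (L).

*Proof.* Let $f\in\Gamma$ be loxodromic. By Corollary 2.4 we may assume that its counterpart $g$ is loxodromic too. The first step follows [BC].

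Let $l$ be the translation length of $f$, and $\rho_f$ the distance from $o$ to its axis. Then
$$\cosh\rho_f\,\sinh(l/2)\le\sinh\bigl(d(o,fo)/2\bigr).$$
The lower bound on $l$ thus gives a computable $\rho\ge\max(\rho_f,\rho_g)$.

If $hfh^{-1}=g$, then $h^{-1}o$ is within $\rho$ of the axis of $f$. So $h=h_0f^n$ with $d(o,h_0o)\le2\rho+d(o,fo)$. There are finitely many such $h_0$, because $\langle f\rangle$ has finite index in its centralizer, and (E1) lists them. For each, put $u_i=h_0^{-1}g_ih_0$. We must decide whether some $n$ satisfies
$$f^nf_if^{-n}=u_i\quad\text{for all }i.\tag{3.1}$$

Put $\delta_i(n)=d(o,f^nf_if^{-n}o)$. This differs by at most $2\rho$ from a convex function of $n$, namely the displacement of $f_i$ along the axis of $f$. We search for one of the following.

- (a) A positive power of $f$ commuting with all $f_i$.
- (b) An index $i$ and $k>0$ such that both $\delta_i(\pm k)$ exceed $\max(\delta_i(0),d(o,u_io))+4\rho$.
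- (c) Coordinates in which $f$ is the monomial map of a matrix $M\in\mathrm{GL}_2(\mathbb Z)$, and $f_i=t_iN_i$. Here $N_i\in\mathrm{GL}_2(\mathbb Z)$ commutes with $M$, $t_i\in(\mathbb K^*)^2$, and some $t_i$ has infinite order.

Each outcome leaves finitely many $n$ to test. In case (a) this is clear. In case (b), convexity forces $|n|<k$.

In case (c), (3.1) requires $u_i=t_i'N_i$ with $t_i'=M^nt_i$. Take $t_i$ of infinite order. By (E2), find a homomorphism $\chi$ to $\mathbb Z$ on the group generated by the coordinates of $t_i$ and $t_i'$, with $\chi(t_i)\neq0$ in $\mathbb Z^2$. The matrix $M$ is hyperbolic and has irrational eigenlines. So $M^n\chi(t_i)=\chi(t_i')$ bounds $|n|$ effectively.

It remains to see that the search terminates. If (b) never occurs, then convexity shows that each $\delta_i$ is bounded in one direction, say for $n\geq0$.

Let $Y_k$ be the Zariski closure of $\{f^nf_if^{-n}:n\ge k\}$ in $\mathrm{Cr}$. The maps of degree at most $d$ form a closed Noetherian subspace, and conjugation by $f$ is a homeomorphism [BF]. So $Y_k=Y_{k+1}$ for some $k\ge0$, and then for all $k\in\mathbb Z$. Thus $\delta_i$ is bounded on $\mathbb Z$, and $\Gamma$ fixes both ends of the axis.

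Let $\Gamma_0$ be the normal subgroup fixing the axis pointwise. It contains $[\Gamma,\Gamma]$, so (a) holds if it is finite.

Otherwise we use Cantat's theorem ([DP], Appendix): a subgroup of $\mathrm{Cr}$ which contains a loxodromic element and has an infinite normal subgroup of bounded degree is conjugate into $(\mathbb K^*)^2\rtimes\mathrm{GL}_2(\mathbb Z)$. Since $\det(M-1)\ne0$, conjugation by a torus element makes $f$ monomial. The matrices $M^nN_iM^{-n}$ are bounded, so $N_i$ commutes with a power of $M$, and hence with $M$. If all $t_i$ have finite order we get (a). Otherwise we get (c). ∎

*Proof of Theorem 3.5.* Compute the types of both sequences by Corollary 2.4. If they differ, there is no conjugator. Otherwise one of Lemmas 3.6–3.9 decides the question. If the answer is positive, enumeration finds a conjugator. ∎

Running through all isomorphisms between two finite subgroups of $\mathrm{Cr}$, we can also decide whether they are conjugate as subgroups.

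**Example 3.10.** Let $f=(x+1,x^2y)$ and $g_a=(x+1,x(x+a)y)$. Then $\Sigma(f)=\mathbb Z$ and $\Sigma(g_a)=\mathbb Z\cup(-a+\mathbb Z)$. So the two maps are twists, and they are not conjugate if $a\notin\mathbb Z$. For a positive integer $a$ they are conjugate by
$$\bigl(x,\ x(x+1)\cdots(x+a-1)\,y\bigr).$$
The set of $a$ admitting a conjugator of degree at most $N$ is constructible and contained in $\mathbb Z$, hence finite. Therefore the least degree of a conjugator tends to infinity with $a$, although $f$ and $g_a$ are all cubic.

## 4. Remarks on other ground fields

**Remark 4.1.** The arithmetic of $\overline{\mathbb Q}$ enters only through (E1)–(E4). Theorem 3.5 therefore holds over every computable algebraically closed subfield of $\mathbb C$ for which these algorithms are available.

**Remark 4.2.** Algebraic closedness is essential in Lemma 2.3, where torsors under connected groups over $\mathbb K(t)$ are trivial. Characteristic zero is essential in Lemma 3.1, since Artin–Schreier covers with a fixed branch locus vary in families. Our argument therefore does not answer the following.

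**Question.** Is conjugacy decidable in the plane Cremona group over $\mathbb Q$, or over a finite field?
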